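\documentclass[10pt]{amsart}
\usepackage{hyperref,enumerate,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\ra}{\rightarrow}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\chr}{char}

\begin{document}
\title[Algebraic relations between consecutive values]{Algebraic relations between consecutive values of multiplicative functions in arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be multiplicative functions with values in a field. We show that if a polynomial relation $P(f(n),g(n+1))=0$ holds non-trivially on a set of positive upper logarithmic density, then $f(p)^m=p^r$ for some integers $m\geq1$ and $r$, outside a set of primes with finite sum of reciprocals. The exponents and this sum are bounded in terms of the density and the degree of $P$ alone, uniformly over all fields. In particular, we classify the integer-valued multiplicative functions whose gaps concentrate modulo arbitrarily large primes. This is a local strengthening of a conjecture of Mangerel. The main new tool is an entropy decrement argument in which sign patterns are replaced by algebraic varieties.
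\end{abstract}
\maketitle

\section{Introduction and Main Results}
\subsection{Motivation}
The value of a multiplicative function at $n$ is expected to say little about its value at $n+1$. We study the algebraic form of this principle: when can $f(n)$ and $f(n+1)$ satisfy a polynomial equation for a positive proportion of $n$? Call a set of primes \emph{sparse} if its sum of reciprocals converges.

\begin{ex}\label{ex:mono}
The function $f(n)=n$ satisfies $f(n+1)=f(n)+1$ in every field, the Liouville function satisfies $\lambda(n+1)^2=\lambda(n)^2$, and $f(n)=\lambda(n)\sqrt n$ satisfies $f(n+1)^2=f(n)^2+1$. In each case $f(p)^m=p^r$ for fixed $m$ and $r$. Altering $f$ on a sparse set of odd primes preserves the relation for a positive proportion of $n$.
\end{ex}

In characteristic zero much is known about relations that hold for \emph{all} large $n$; see S\'ark\"ozy \cite{Sar}, Bell, Bruin and Coons \cite{BBC}, and Elliott and Kish \cite{EK}, as well as the work of Klurman and Mangerel \cite{KM} on unimodular functions. Relations that hold only with positive density were taken up by Mangerel. He showed in \cite{ManEq} that if $f$ is complex-valued and $f(n+a)=cf(n)\neq0$ with positive upper logarithmic density, then $|f(p)|=1$ outside a sparse set. In \cite{ManGap} he asked for a classification in the case of the equation $Af(n+a)=Bf(n)+b$, and conjectured the answer for integer-valued $f$ and $A=B=1$. He proved the conjecture when the primes with $p\mid f(p)$ have positive Dirichlet density and, under the Extended Riemann Hypothesis, when they do not form a sparse set. More recently \cite{ManExt} he has bounded the concentration of the gaps of real additive functions.

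The results on positive density are obtained by composing $f$ with characters and estimating correlations, following Tao \cite{Tao}. Over a large finite field this method meets a barrier, described in \cite[Sec.~2.1]{ManGap}. The non-trivial Fourier coefficients of the uniform measure on the line $v=u+1$ in $(\mb F_q^\times)^2$ are normalised Jacobi sums, of size $O(q^{-1/2})$. Thus, as $q$ grows, the pairs $(f(n),f(n+1))$ might all lie on this line while every non-trivial correlation tends to zero. In this paper we get past this barrier, and show that Example \ref{ex:mono} accounts for all polynomial relations in all fields.

\subsection{Relations over an arbitrary field}
For $\mc A\subseteq\mb N$, and for a function $f$ from $\mb N$ to a field $K$, put
$$
\PP_x(\mc A):=\Big(\sum_{n\leq x}\frac1n\Big)^{-1}\sum_{\substack{n\leq x\\ n\in\mc A}}\frac1n,\qquad
\Delta(f;m,r;y):=\sum_{\substack{p\leq y\\ f(p)^m\neq p^r}}\frac1p .
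$$
Here $p^r$ is computed in $K$, and the prime $\chr K$, if there is one, always counts as an exception. Let $L_i(n)=a_in+b_i$, $i=1,2$, have integer coefficients with $a_i\geq1$, $b_i\geq0$ and $a_1b_2\neq a_2b_1$.

\begin{thm}\label{thm:main}
Let $\delta\in(0,1)$ and $D\geq1$. There is $M=M(\delta,D,L_1,L_2)$ such that the following holds for every $y\geq2$ and every $x\geq x_0(y,\delta,D,L_1,L_2)$. Let $K$ be any field, let $f,g:\mb N\ra K$ be multiplicative, and let $P\in K[U,V]$ be a non-zero polynomial of degree at most $D$ with no non-constant factor in $K[V]$. If
\begin{equation}\label{eq:hyp}
\PP_x\big(P(f(L_1(n)),g(L_2(n)))=0,\ f(L_1(n))g(L_2(n))\neq0\big)\geq\delta,
\end{equation}
then $\Delta(f;m,r;y)\leq M$ for some integers $1\leq m\leq M$ and $|r|\leq M$.
\end{thm}

The condition on $P$ only excludes relations that do not involve $f$. If $K,f,g,P$ are fixed and \eqref{eq:hyp} holds for arbitrarily large $x$, we may let $y\ra\infty$ and obtain $\Delta(f;m,r;\infty)\leq M$. Since $M$ does not depend on $K$, this has content even for finite fields. For a fixed field we get the following criterion.

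\begin{cor}\label{cor:iff}
Let $K$ be a field, let $f:\mb N\ra K^\times$ be multiplicative and let $h\geq1$. The following are equivalent:
\begin{enumerate}[(i)]
\item for some non-zero $P\in K[U,V]$, the equation $P(f(n),f(n+h))=0$ holds on a set of positive upper logarithmic density;
\item there are integers $m\geq1$ and $r$ such that $f(p)^m=p^r$ outside a sparse set.
\end{enumerate}
In positive characteristic one may take $r=0$.
\end{cor}

\subsection{Gaps modulo primes}
For linear relations only two exponents occur.

\begin{thm}\label{thm:linear}
Let $\delta\in(0,1)$ and $a\in\mb Z\setminus\{0\}$. There is $M=M(\delta,a)$ such that the following holds for every $y\geq 2$ and $x\geq x_0(y,\delta,a)$. Let $K$ be any field, let $f:\mb N\ra K$ be multiplicative and let $A,B,b\in K^\times$. If
$$
\PP_x\big(Af(n+a)=Bf(n)+b\big)\geq\delta,
$$
then $\Delta(f;m,r;y)\leq M$ for some $1\leq m\leq M$ and $r\in\{0,m\}$. The same holds for $b=0$ if only those $n$ with $f(n)\neq0$ are counted.
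\end{thm}

With $K=\mb C$ this determines the shape of the functions in \cite[Problem 1.4]{ManGap}. With $K=\mb F_\ell$ it shows that a congruence modulo a \emph{single} prime makes $f^m$ a local power map with \emph{bounded} exponent, outside a sparse set. In \cite{ManGap} local power maps arise with unknown exponents, and only at primes $\ell\mid f(\ell)$. This is why Kummer theory and extra hypotheses are needed there.

\begin{cor}\label{cor:mod}
Let $f:\mb N\ra\mb Z$ be multiplicative, and suppose that $\{p:|f(p)|\neq p^r\}$ is not sparse for any integer $r\geq0$. Fix $h,D\geq1$. Then, as $x$ and the prime $\ell$ tend to infinity independently,
$$
\max_{\substack{0\neq P\in\mb F_\ell[U,V]\\ \deg P\leq D}}\PP_x\big(P(f(n),f(n+h))\equiv0 \ (\mathrm{mod}\ \ell),\ \ell\nmid f(n)f(n+h)\big)\ra0 .
$$
If the hypothesis is assumed only for $r=0$ and $r=1$, we still have
$$
\max_{b\not\equiv0\ (\mathrm{mod}\ \ell)}\PP_x\big(f(n+h)-f(n)\equiv b\ (\mathrm{mod}\ \ell)\big)\ra0 .
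$$
\end{cor}

No relation between $\ell$ and $x$ is required, and no growth condition on $f$. The corollary applies, for instance, to $\phi$, $\sigma$, the divisor function and Ramanujan's $\tau$, all of which are even at odd primes. Its second assertion is a local form of \cite[Conjecture 1.5]{ManGap}, and the conjecture itself is a by-product.

\begin{cor}\label{cor:conj}
Let $f:\mb N\ra\mb Z$ be multiplicative, with $\{p:|f(p)|\neq1\}$ not sparse. If $ab\neq0$ and $f(n+a)=f(n)+b$ on a set of positive upper logarithmic density, then $|f(p)|=p$ outside a sparse set. If $f$ is also completely multiplicative, then some divisor $d$ of $a$ satisfies $f(d)\mid b$ and $(a/d)\mid(b/f(d))$.
\end{cor}

\begin{rem}
We do not know whether one may take $y=x$ in Theorem \ref{thm:main}. Also, our proof needs logarithmic averages. A version of Tao's theorem for ordinary averages is given in the recent preprint \cite{OAI}, but the argument of Section \ref{sec:entropy} would need such a version as well.
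\end{rem}

\section*{Notation and Conventions}
\noindent The letters $p,p',q,q',\ell$ denote primes from now on. The \emph{mass} of a set of primes is its sum of reciprocals. We write $e(\theta)=e^{2\pi i\theta}$ and $t_+=\max\{t,0\}$. Shannon entropy and mutual information are denoted by $\mb H$ and $\mb I$. For $C\subseteq(K^\times)^2$ we put $aC:=\{(au,av):(u,v)\in C\}$. Implied constants may depend on the densities, degrees, shifts and linear forms in the statement being proved, but never on the field, the functions or the coefficients.

\section{Proof Ideas}
After some reductions, $f=g$ is completely multiplicative and $(f(n),f(n+h))$ lies on an irreducible curve $C$ with probability $\delta$. Multiplying by a prime $p$ gives
\begin{equation}\label{eq:dilate}
(f(n),f(n+ph))\in f(p)C
\end{equation}
for a proportion $\delta$ of the multiples $n$ of $p$. The proof then has three parts.

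\subsection{Removing the divisibility condition}
We first show that for most $p$, \eqref{eq:dilate} holds for a positive proportion of \emph{all} $n$. Tao's entropy decrement argument \cite{Tao}, refined by Tao and Ter\"av\"ainen \cite{TT}, would give this if $f$ took boundedly many values. Here the values can be neither counted nor discretised. We record instead an irreducible variety that contains $(f(n+1),\dots,f(n+N))$. A new equation adds entropy only when it lowers the dimension, which cannot happen often. B\'ezout's theorem controls the amount added, much as in Heintz's bound for zero patterns \cite{Hei}.

\subsection{From curves to lines}
Eliminating a common neighbour from two instances of \eqref{eq:dilate} places $(f(n),f(n+(p-q)h))$ on a curve depending on $f(p)$ and $f(q)$. A typical even number is a difference of two primes in many ways, so many of these curves must share a component. This kind of coincidence is familiar from the work of Elekes and Szab\'o \cite{ES}. It leads to a functional equation, akin to one studied by Bogomolov and Tschinkel \cite{BT}, which we solve in every characteristic. The outcome is that $C$ becomes a line when $f$ is replaced by a rational power of itself.

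\subsection{Lines}
For a line, $f(n+d)-f(n)$ has a popular value for a dense set of $d$. We use almost-periodicity, in the spirit of Croot and Sisask \cite{CS}, and compare dilations by two primes, as in the proofs that irrational frequencies are absent in \cite{FH,TT}. This shows that the popular value can be taken to be exactly linear in $d$. Finally, multiplication by $p/f(p)$ permutes the boundedly many popular slopes, and so $p/f(p)$ has bounded order unless the only slope is zero.

\section{Background and auxiliary results}
\subsection{Passing to a limit}\label{subsec:limit}
Take a sequence $x_\nu\ra\infty$, algebraically closed fields $K_\nu$, and a non-principal ultrafilter on the indices $\nu$. Until the end of Section \ref{sec:proofs}, functions on $\mb N$, subsets of $\mb N$ and field elements may depend on $\nu$, and statements about them are required to hold for almost all $\nu$. Thus field elements range over the ultraproduct $K$ of the $K_\nu$, which is algebraically closed. Primes, shifts, degrees, lengths and real parameters do not depend on $\nu$.

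Let $\PP$ be the limit of $\PP_{x_\nu}$ along the ultrafilter, and let $\E$ be the corresponding mean on uniformly bounded functions. Then
\begin{equation}\label{eq:invar}
\E\,\varphi(n+1)=\E\,\varphi(n),\qquad \E\,1_{d\mid n}\varphi(n)=\frac1d\,\E\,\varphi(dn).
\end{equation}
We call $f$ \emph{nearly monomial} if $\{p:f(p)^m\neq p^r\}$ has mass $O(1)$ for some integers $1\leq m\ll1$ and $|r|\ll1$. We call it \emph{nearly torsion} if we may take $r=0$, and \emph{nearly linear} if we may take $r=m$.

To prove Theorem \ref{thm:main} it suffices to show that \eqref{eq:hyp}, with $\PP$ in place of $\PP_x$, forces $f$ to be nearly monomial. Indeed, take $M$ larger than the resulting implied constants. If no $x_0$ existed for some $y$, a sequence of counterexamples would give a contradiction. The same applies to Theorem \ref{thm:linear}.

In this setting Elliott's dual form of the Tur\'an--Kubilius inequality \cite[Ch.~4]{Ell} reads as follows.

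\begin{lem}\label{lem:Ell}
For bounded $\varphi$ we have $\sum_p p^{-1}|\E\,\varphi(pn)-\E\,\varphi(n)|^2\leq\E|\varphi(n)|^2$.
\end{lem}
\begin{proof}
Apply Bessel's inequality to the orthonormal functions $(p1_{p\mid n}-1)/\sqrt{p-1}$.
\end{proof}

\subsection{Two counting lemmas}
\begin{lem}\label{lem:CS}
Let $\psi$ and finitely many $\varphi_i$ be vectors of norm at most $1$ in a real inner product space, with $\ip{\varphi_i}{\psi}\geq c>0$. If $i,j$ are independent and identically distributed, then $\ip{\varphi_i}{\varphi_j}$ has mean at least $c^2$, and is at least $c^2/2$ with probability at least $c^2/2$.
\end{lem}
\begin{proof}
The mean of the $\varphi_i$ has norm at least $c$.
\end{proof}

\begin{lem}\label{lem:primes}
Let $\mc P$ be a set of $\gg H/\log H$ primes in $(H,2H]$, and let $r(d)$ count the pairs $(p,q)\in\mc P^2$ with $p-q=d$. Then $\sum_d r(d)^3\ll|\mc P|^6/H^2$. Moreover, any set of $\gg|\mc P|^2$ pairs in $\mc P^2$ has $\gg H$ distinct differences.
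\end{lem}
\begin{proof}
Sum the cube of the standard sieve bound $r(d)\ll(|d|/\phi(|d|))H/\log^2H$ over $0<|d|<H$, and add $r(0)^3=|\mc P|^3$. The second claim follows by H\"older's inequality.
\end{proof}

\subsection{Homogeneous relations}
For $1$-bounded functions let
$$
\mb D(g_1,g_2;x)^2:=\sum_{p\leq x}\frac{1-\mathrm{Re}\,g_1(p)\overline{g_2(p)}}{p}.
$$
This satisfies the triangle inequality, and $\mb D(g_1g_3,g_2g_4;x)\leq\mb D(g_1,g_2;x)+\mb D(g_3,g_4;x)$. For large $x$ and $|t|\leq x^2$ we have $\mb D(1,n^{it};x)\ll1$ if and only if $t\ll1/\log x$; see \cite[Sec.~2.1]{ManEq}.

\begin{thm}[Tao {\cite[Thm.~1.3]{Tao}}]\label{thm:Tao}
Let $h\geq1$ and $\eta>0$, and let $x$ be large in terms of $h$ and $\eta$. If $g_1,g_2$ are $1$-bounded multiplicative functions with $|\sum_{n\leq x}g_1(n)g_2(n+h)/n|\geq\eta\log x$, then for $j=1,2$ there are a Dirichlet character $\psi_j$ of modulus $O_{h,\eta}(1)$ and a real $t_j\ll_{h,\eta}x$ with $\mb D(g_j,\psi_j(n)n^{it_j};x)\ll_{h,\eta}1$.
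\end{thm}

The next result is a variant of the projection method of \cite{ManEq} and \cite[Sec.~5]{ManGap}, which builds on ideas of Hal\'asz and Ruzsa.

\begin{prop}\label{prop:hom}
Let $f,g:\mb N\ra K^\times$ be completely multiplicative, $h\geq1$ and $c\in K^\times$. If $\PP(f(n)=cg(n+h))\geq\delta$, then $f$ and $g$ are nearly torsion.
\end{prop}
\begin{proof}
We treat $f$, the case of $g$ being the same. Work at a single large $x=x_\nu$ at which the probability is at least $\delta/2$. Let $\Xi$ be the compact dual of the discrete group $K_\nu^\times$, with its Haar probability measure. By orthogonality, the logarithmic mean of $\chi(f(n))\overline\chi(g(n+h))$ has modulus at least $\delta/4$ for all $\chi$ in a set $\mc X\subseteq\Xi$ of measure at least $\delta/4$. Theorem \ref{thm:Tao} applies to these $\chi$.

For any $\chi\in\Xi$, two of the sets $\chi^j\mc X$ with $0\leq j\leq4/\delta$ intersect. So $\chi^j\in\mc X\mc X^{-1}$ for some $1\leq j\leq4/\delta$. Let $m\ll1$ be $\lfloor4/\delta\rfloor!$ times a common multiple of the orders of the possible Dirichlet characters. By the triangle inequality, for \emph{every} $\chi\in\Xi$ there is $t(\chi)\ll x$ with
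$$
\mb D(\chi\circ f^m,n^{it(\chi)};x)\ll1 .
$$
Comparing $\chi$ with $\chi^2$ gives $2t(\chi)=t(\chi^2)+O(1/\log x)$. Taking suprema yields $\sup_\chi|t(\chi)|\ll1/\log x$. Hence $\mb D(\chi\circ f^m,1;x)^2\ll1$ for all $\chi$. Integrating over $\chi$ shows that $\{p\leq x:f(p)^m\neq1\}$ has mass $O(1)$.
\end{proof}

\section{An entropy decrement argument for varieties}\label{sec:entropy}
The following theorem uses no multiplicativity, and allows any number of shifts.

\begin{thm}\label{thm:entropy}
Let $F:\mb N\ra K$ be any function. For each prime $p$ let $R_p\in K[X_0,\dots,X_k]$ have degree at most $D$, and put
$$
\mc A_p:=\{n:R_p(F(n),F(n+p),\dots,F(n+kp))=0\}.
$$
Then, with $\mc L:=\sum_{p\leq z}1/p$ and $z\geq2$,
$$
\sum_{p\leq z}\frac1p\big(\PP(pn\in\mc A_p)-\PP(n\in\mc A_p)\big)_+\ll_{k,D}\mc L^{3/4}.
$$
\end{thm}
\begin{proof}
We use two facts about irreducible affine varieties \cite{Hei}. A product $W\times W'$ is irreducible of degree $\deg W\cdot\deg W'$. If a polynomial of degree at most $D$ does not vanish identically on $W$, then the components of its zero set in $W$ have dimension $\dim W-1$, and their degrees sum to at most $D\deg W$.

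We construct a sequence of triples $(N,Q,W)$. Here $N,Q\in\mb N$, and $W(n)$ is an irreducible closed subvariety of $\mb A^N$ containing the point $(F(n+1),\dots,F(n+N))$. At each stage the number of values of $W$, and their degrees, are bounded independently of $\nu$. So $W$ is a finite-valued random variable under $\PP$. We track the non-negative quantities
$$
\Phi:=\frac{\mb H(W\mid n\bmod Q)+\E\log\deg W}{N},\qquad \Theta:=\frac{\E\dim W}{N}.
$$
Start with $N=Q=1$ and $W=\mb A^1$, so that $\Phi=0$ and $\Theta=1$. For each prime $p$, in increasing order, perform the following two operations.

\smallskip\noindent\underline{Doubling:} As long as $N<(k+1)p$, replace $W(n)$ by $W(n)\times W(n+N)$ and $N$ by $2N$. This leaves $\Theta$ unchanged. By subadditivity of entropy and translation invariance, it does not increase $\Phi$. The resulting length $N_p$ satisfies $N_p\asymp p$.

\smallskip\noindent\underline{Cutting:} Let $j=j(n)\in[1,p]$ be determined by $p\mid n+j$. For $1\leq i\leq p$ let $R_{p,i}$ be the polynomial $R_p(X_i,X_{i+p},\dots,X_{i+kp})$ on $\mb A^{N_p}$. Let $\mc C$ be the event that $n+j\in\mc A_p$ but $R_{p,j}$ does not vanish identically on $W(n)$. On $\mc C$, let $W^+(n)$ be a component of $W(n)\cap\{R_{p,j}=0\}$ containing our point. Off $\mc C$, let $W^+(n)=W(n)$. Put
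$$
\e_p:=\PP(\mc C),\qquad I_p:=\mb I(W;j),
$$
and then replace $(Q,W)$ by $(Qp,W^+)$.

\smallskip
Cutting lowers $\Theta$ by $\e_p/N_p$. Therefore
\begin{equation}\label{eq:cuts}
\sum_p\frac{\e_p}{p}\ll1 .
\end{equation}
To find its effect on $\Phi$, note that
$$
\mb H(W^+\mid n\bmod Qp)\leq\mb H(W\mid n\bmod Qp)+\mb H(1_{\mc C})+\mb H(W^+\mid W,j,1_{\mc C}).
$$
Since $j$ is independent of $n\bmod Q$, the first term on the right is at most $\mb H(W\mid n\bmod Q)-I_p$. The second is at most $2\sqrt{\e_p}$. For the third, condition on $\mc C$ and on the values of $W$ and $j$. Then $W^+$ is one of the components $W_s$, with probability $\pi_s$, say. By Jensen's inequality,
$$
\sum_s\pi_s\log\frac{\deg W_s}{\pi_s}\leq\log\sum_s\deg W_s\leq\log(D\deg W).
$$
Hence $\mb H(W^+\mid W,j,1_{\mc C})+\E\log\deg W^+\leq\E\log\deg W+\e_p\log D$. Altogether, cutting increases $\Phi$ by at most $(O(\sqrt{\e_p})-I_p)/N_p$. As $\Phi$ stays non-negative, \eqref{eq:cuts} and the Cauchy--Schwarz inequality give
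\begin{equation}\label{eq:info}
\sum_{p\leq z}\frac{I_p}{p}\ll\sum_{p\leq z}\frac{\sqrt{\e_p}}p\ll\mc L^{1/2}.
\end{equation}

Now let $W$ be the variety just before the cut at $p$. By \eqref{eq:invar}, $\PP(n+j\in\mc A_p)=\PP(pn\in\mc A_p)$. By Pinsker's inequality, the law of $(W,j)$ is within $\sqrt{I_p}$ of the product of its marginals in total variation. Thus
$$
\PP(pn\in\mc A_p)-\e_p\leq\PP(R_{p,j}|_W=0)\leq\frac1p\sum_{i=1}^p\PP(R_{p,i}|_W=0)+\sqrt{I_p}.
$$
If $R_{p,i}$ vanishes on $W(n)$, then $n+i\in\mc A_p$. So the right-hand side is at most $\PP(n\in\mc A_p)+\sqrt{I_p}$. The theorem follows from \eqref{eq:cuts}, \eqref{eq:info} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{cor}\label{cor:dense}
Let $f:\mb N\ra K^\times$ be completely multiplicative, and let $C\subseteq(K^\times)^2$ be the zero set of a polynomial of degree at most $D$. Suppose that $h\geq1$ and $\PP((f(n),f(n+h))\in C)\geq\delta$. Put
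$$
E_p:=\{n:(f(n-ph),f(n))\in f(p)C\},\qquad \mc P_H:=\{H<p\leq2H:\PP(E_p)\geq\delta/4\}.
$$
Then there are arbitrarily large $H$ for which $|\mc P_H|\gg H/\log H$, and $\PP(E_p\cap E_q)\geq\delta^2/32$ for $\gg|\mc P_H|^2$ pairs $(p,q)\in\mc P_H^2$.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:entropy} with $k=h$ and $\mc A_p=E_p-ph$. By multiplicativity, $\PP(pn\in\mc A_p)\geq\delta$. So $\PP(E_p)$ has average at least $\delta/2$ over the primes of infinitely many dyadic intervals, which gives the first claim. The second is Lemma \ref{lem:CS}.
\end{proof}

\section{Linear relations}
In this section $F:\mb N\ra K^\times$ is completely multiplicative. For $(d,T)$ in the additive group $G:=\mb Z\times K$ put
$$
\mu(d,T):=\PP(F(n+d)=F(n)+T)=\mu(-d,-T).
$$

\begin{prop}\label{prop:popular}
Suppose that for arbitrarily large $H$ there are at least $\delta H$ integers $d\in[1,H]$ with $\mu(d,T_d)\geq\delta$ for some $T_d\in K$. Then $F$ is nearly torsion or nearly linear.
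\end{prop}

\begin{cor}\label{cor:line}
Let $h\geq 1$ and $\lambda,c\in K$. If $\PP(F(n)=\lambda F(n+h)+c)\geq\delta$, then $F$ is nearly torsion or nearly linear.
\end{cor}
\begin{proof}
Apply Corollary \ref{cor:dense} to the line $u=\lambda v+c$. For $n\in E_p\cap E_q$ we have
$$
F(n-ph)-F(n-qh)=c(F(p)-F(q)).
$$
By Lemma \ref{lem:primes}, the hypothesis of Proposition \ref{prop:popular} holds with a smaller $\delta\gg1$.
\end{proof}

\subsection{Setting up Proposition \ref{prop:popular}}
Let $\mc V$ be the set of functions $\varphi(n,t)$ such that $\varphi(n,\cdot)$ is, for each $n$, a finitely supported probability measure on the field. On the real span of $\mc V$, modulo null vectors, we use the inner product and operators
$$
\ip\varphi\psi:=\E\sum_t\varphi(n,t)\psi(n,t),
$$
$$
(\tau_{(d,T)}\varphi)(n,t):=\varphi(n+d,t+T),\qquad (J_p\varphi)(n,t):=\varphi(pn,F(p)t).
$$
Both operators preserve $\mc V$, and $\tau$ is an action of $G$ by isometries. Let $\xi(n,\cdot)$ be the point mass at $F(n)$. Then
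\begin{equation}\label{eq:rules}
\ip{\tau_\gamma\xi}{\xi}=\mu(\gamma),\qquad J_p\xi=\xi,\qquad \tau_{(d,T)}J_p=J_p\tau_{(pd,F(p)T)} .
\end{equation}
For $\varphi,\psi\in\mc V$ we have $\ip\varphi\psi\geq0$, and
\begin{equation}\label{eq:fibre}
\sum_{T\in S}\ip{\tau_{(d,T)}\varphi}{\psi}\leq1\quad\text{for every finite }S\subseteq K .
\end{equation}
Lemma \ref{lem:Ell} shows that for $\varphi,\psi\in\mc V$ and $\alpha>0$,
\begin{equation}\label{eq:TK}
|\ip{J_p\varphi}{J_p\psi}-\ip\varphi\psi|\leq\alpha,\qquad \big|\|J_p\varphi-J_p\psi\|^2-\|\varphi-\psi\|^2\big|\leq\alpha
\end{equation}
for all $p$ outside a set of mass $O(\alpha^{-2})$. We call $\gamma\in G$ an \emph{$\e$-period} of $\varphi$ if $\|\tau_\gamma\varphi-\varphi\|\leq\e$. From now on we assume the hypothesis of Proposition \ref{prop:popular}, and $H$ is one of the integers it provides.

\begin{lem}\label{lem:periods}
For each $\e>0$ there is $c=c(\e,\delta)\in(0,1)$ with the following property. For each $H$ there are $\eta\in\mc V$ with $\ip\eta\xi\geq\delta$, and a set $\mc J$ of at least $cH$ out of $H$ consecutive integers, such that $\eta$ has an $\e$-period $\gamma_j$ with first coordinate $j$ for every $j\in\mc J$.
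\end{lem}
\begin{proof}
Let $\mc S:=\{(d,T):|d|\leq H,\ \mu(d,T)\geq\delta^2/2\}$. By \eqref{eq:fibre}, $|\mc S|\ll H$. Write $\beta_d:=(d,T_d)\in\mc S$, and let $B_d$ be the set of those $\beta_{d'}$ with $\beta_{d'}-\beta_d\in\mc S$. Lemma \ref{lem:CS}, applied to the vectors $\tau_{\beta_d}\xi$, shows that $|B_d|\gg H$ for $\gg H$ values of $d$.

For $B\subseteq\mc S$ let $a(B):=|B|^{-1}\sum_{\gamma\in B}\tau_\gamma\xi$. Give $\mc S$ the uniform probability measure. The operator $\omega\mapsto|\mc S|^{-1}\sum_{\gamma}\omega(\gamma)\tau_\gamma\xi$ on $L^2(\mc S)$ has Hilbert--Schmidt norm $1$. So for each $k$ it is within $k^{-1/2}$, in operator norm, of a contraction of rank at most $k$. The vectors $a(B)$ with $|B|\gg H$ are images of functions of norm $O(1)$. They can therefore be split into $O_\e(1)$ classes of diameter at most $\e/2$.

By the pigeonhole principle there are $\gg_\e H$ values of $d$ for which the vectors $a(B_d)$ lie in one class, and the vectors $a(B_d-\beta_d)=\tau_{-\beta_d}a(B_d)$ also lie in one class. Fix such a value $d_0$ and put $\eta:=a(B_{d_0})$. Then $\ip\eta\xi\geq\delta$, and $\beta_d-\beta_{d_0}$ is an $\e$-period of $\eta$ for each of these $d$.
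\end{proof}

\subsection{Finding a slope}
Given $Q\in\mb N$ and $s\in K$, put $A_{N,s}:=N^{-1}\sum_{i=1}^N\tau_{(iQ,is)}$ and
\begin{equation}\label{eq:w}
w_N(s):=\|A_{N,s}\xi\|^2=\frac1{N^2}\sum_{i,i'\leq N}\mu\big((i-i')Q,(i-i')s\big).
\end{equation}

\begin{lem}\label{lem:slope}
There are $Q\in\mb N$ and $\kappa>0$, depending only on $\delta$, such that the following holds. If $\chr K$ is zero or exceeds $16/\delta^2$, then for every large $N$ there is $s_N\in K$ with $w_N(s_N)\geq\kappa$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:periods} with $\e:=\delta^4/10^4$. Pass to a sequence of $H$ along which $|\mc J\cap(\mc J+d)|/H$ converges, to $\rho(d)\in[0,1]$ say, for each $d\in\mb Z$. The function $\rho$ is positive definite, so $\rho(d)=\int e(d\theta)\,d\sigma(\theta)$ for a measure $\sigma$ on $\mb R/\mb Z$ of total measure at most $1$. By the Cauchy--Schwarz inequality, $N^{-2}\sum_{i,i'\leq N}\rho(i-i')\geq c^2$ for every $N$. Hence $\sigma(\{0\})\geq c^2$.

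\smallskip\noindent\underline{Step 1: Choosing two primes.} Let $R$ and $z$ be large in terms of $\delta$, and put $Q:=R!$ and $\mc L:=\sum_{p\leq z}1/p$. Choose $p,p'\leq z$ independently, giving each prime a probability proportional to its reciprocal. Call $p$ \emph{regular} if $\ip{J_p\eta}\xi\geq\delta/2$ and
\begin{equation}\label{eq:regular}
\|J_p\tau_{\gamma_j}\eta-J_p\eta\|\leq2\e
\end{equation}
for all but $c^4H/16$ of the $j\in\mc J$. By \eqref{eq:TK} and Markov's inequality the irregular primes have mass $O(1)$, so $p$ is regular with probability at least $1/2$. By Lemma \ref{lem:CS}, with probability at least $\delta^2/32$ both primes are regular and $\ip{J_p\eta}{J_{p'}\eta}\geq\delta^2/8$.

Next consider
$$
\Lambda(p,p'):=(\sigma\times\sigma)\{(\theta,\theta'):p\theta=p'\theta',\ Q\theta'\neq0\}.
$$
Fix $p,\theta,\theta'$ with $Q\theta'\neq0$. If $\theta'$ is irrational, at most one $p'$ satisfies $p'\theta'=p\theta$. Otherwise $\theta'$ has some order $k>R$, and these $p'$ lie in one residue class modulo $k$. By the Brun--Titchmarsh inequality they have mass $O(1+\mc L/\phi(k))$. So $\Lambda$ has mean $O(\mc L^{-1}+R^{-1/2})$, and we can require in addition that $\Lambda(p,p')\leq c^4/2$. Passing to a subsequence, we may assume that the same pair $p,p'$ serves for every $H$.

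\smallskip\noindent\underline{Step 2: Periods above every multiple of $Q$.} Let $\Pi$ and $\Pi'$ be the sets of $4\e$-periods of $J_p\eta$ and $J_{p'}\eta$. They are symmetric and contain $0$. Suppose that $\rho(pd)\geq c^4/4$. For large $H$ there are $j,j+pd\in\mc J$ that both satisfy \eqref{eq:regular}. Write $\gamma_{j+pd}-\gamma_j=(pd,F(p)T)$. Then $\tau_{(d,T)}J_p\tau_{\gamma_j}\eta=J_p\tau_{\gamma_{j+pd}}\eta$ by \eqref{eq:rules}, and so $(d,T)\in\Pi$. The same reasoning applies to $p'$.

For each integer $i$ we have
$$
\lim_{Y\ra\infty}\frac1Y\sum_{d\leq Y}\rho(pd)\rho(p'(iQ-d))=\iint_{p\theta=p'\theta'}e(p'iQ\theta')\,d\sigma(\theta)\,d\sigma(\theta')\geq c^4-\Lambda(p,p')\geq\frac{c^4}2 .
$$
So for some $d$ both factors on the left are at least $c^4/4$. Consequently, if $H$ is large in terms of $N$, then each of $Q,2Q,\dots,NQ$ is the first coordinate of an element of $\Pi+\Pi'$.

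\smallskip\noindent\underline{Step 3: Linearity.} Put $\Psi(\gamma):=\ip{\tau_\gamma J_p\eta}{J_{p'}\eta}$. Adding an element of $\Pi+\Pi'$ to $\gamma$ changes $\Psi$ by at most $8\e$. If $(0,T)$ is a sum of three such elements, then
$$
\Psi(0,iT)\geq\delta^2/8-24i\e\geq\delta^2/16\qquad(0\leq i\leq16/\delta^2).
$$
By \eqref{eq:fibre} these $iT$ are not all distinct, so $T=0$. It follows that for $1\leq i\leq N$ the element of $\Pi+\Pi'$ with first coordinate $iQ$ is unique, and by induction that it equals $(iQ,is)$ for a single $s\in K$.

The mean of $\rho(piQ)$ over $i\in\mb N$ is at least $\sigma(\{0\})\geq c^2$. So for large $N$, at least $c^2N/2$ of the $i\leq N$ have $\rho(piQ)\geq c^4/4$. For these $i$ we have $(iQ,is)\in\Pi$ by Step 2 and uniqueness, whence $\ip{\tau_{(iQ,is)}\xi}{J_p\eta}\geq\delta/2-4\e\geq\delta/4$. For the other $i$ this inner product is non-negative. Thus $\|A_{N,s}\xi\|\geq\delta c^2/8$.
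\end{proof}

\subsection{Proof of Proposition \ref{prop:popular}}
Let $Q,\kappa$ be as in Lemma \ref{lem:slope}, and put $\ell_0:=\max\{16/\delta^2,8/\kappa\}$.

Suppose first that $\chr K$ is a prime $\ell\leq\ell_0$. Put $k:=\lceil8/\delta^2\rceil$, and apply Lemma \ref{lem:periods} with $\e=\delta/(4k\ell_0)$ and $H$ large. Two elements of $\mc J$ are at distance $O(1)$, so $\eta$ has a $2\e$-period $\gamma=(d,T)$ with $0<d\ll1$. For $1\leq i\leq k$ the element $i\ell\gamma=(i\ell d,0)$ is a $\delta/2$-period, so $\ip{\tau_{(i\ell d,0)}\xi}{\eta}\geq\delta/2$. By Lemma \ref{lem:CS} the mean of $\mu((i-i')\ell d,0)$ over $i,i'\leq k$ is at least $\delta^2/4$. Hence $\mu(i\ell d,0)\geq\delta^2/8$ for some $0<i<k$, and $F$ is nearly torsion by Proposition \ref{prop:hom}.

Now let $\chr K$ be zero or greater than $\ell_0$, and put $N_0:=\lceil8/\kappa\rceil$. At most a proportion $\kappa/4$ of the pairs $i,i'\leq N_0$ are equal in $K$. So \eqref{eq:fibre} and \eqref{eq:w} give $\sum_{s\in S}w_{N_0}(s)\leq1+\kappa|S|/4$ for finite $S\subseteq K$. Thus at most $4/\kappa$ elements $s$ have $w_{N_0}(s)\geq\kappa/2$.

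Splitting $[1,N]$ into blocks of length $N'$ gives $\sqrt{w_N(s)}\leq\sqrt{w_{N'}(s)}+N'/N$. Hence $w_N(s)$ converges to $w(s):=\inf_Nw_N(s)$. Moreover, for large $N$ the element $s_N$ of Lemma \ref{lem:slope} lies in the finite set just described. Some value of $s_N$ recurs infinitely often, so $w(s)\geq\kappa$ for some $s$.

At most $4/\kappa$ elements have $w(s)\geq\kappa/2$. We can therefore find an interval $[\kappa_1-2\alpha,\kappa_1)\subseteq[\kappa/2,\kappa]$, with $\alpha\gg1$, that contains no value of $w$. The set
$$
S:=\{s\in K:w(s)\geq\kappa_1\}
$$
is non-empty and of size $O(1)$. We claim that
\begin{equation}\label{eq:permute}
\frac p{F(p)}\,S\subseteq S\quad\text{for all $p$ outside a set of mass }O(1).
\end{equation}

Fix $s\in S$ and $y\geq2$, and let $N$ be large. The vector $\zeta:=A_{N,s}^*A_{N,s}\xi\in\mc V$ satisfies $\ip\zeta\xi=w_N(s)\geq\|\zeta\|^2$, so $\|\xi-\zeta\|^2\leq1-\kappa_1$. By \eqref{eq:TK}, $\|\xi-J_p\zeta\|^2\leq1-\kappa_1+\alpha$ outside a set of mass $O(1)$. Take $p\leq y$ outside this set, and put $s':=ps/F(p)$ and $N':=\lfloor\sqrt N\rfloor$. For $i\leq N'$, the measures $\tau_{(ipQ,ips)}\zeta(n,\cdot)$ and $\zeta(n,\cdot)$ differ by $O(y/\sqrt N)$ in total variation, uniformly in $n$. By \eqref{eq:rules}, $(iQ,is')$ is therefore an $O(y/\sqrt N)$-period of $J_p\zeta$. Hence
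\begin{align*}
w_{N'}(s')&\geq2\ip{A_{N',s'}\xi}{J_p\zeta}-\|J_p\zeta\|^2\\
&=1-\|\xi-J_p\zeta\|^2+O(y/\sqrt N)\geq\kappa_1-\alpha+O(y/\sqrt N).
\end{align*}
Only finitely many $s'$ arise from $p\leq y$. So if $N$ is large enough then $w(s')>\kappa_1-2\alpha$, and thus $s'\in S$. The bound for the exceptional mass does not depend on $y$, and \eqref{eq:permute} follows.

If $S=\{0\}$, then $w_{N_0}(0)\geq\kappa/2$. By \eqref{eq:w}, $\mu(iQ,0)\geq\kappa/4$ for some $0<i<N_0$, and $F$ is nearly torsion by Proposition \ref{prop:hom}. Otherwise let $m:=|S\setminus\{0\}|\geq1$. If $p\neq\chr K$ satisfies the inclusion in \eqref{eq:permute}, then $p/F(p)$ permutes $S\setminus\{0\}$, and so $F(p)^m=p^m$. Thus $F$ is nearly linear. \qed

\section{Reduction from curves to lines}
\begin{prop}\label{prop:curve}
Let $f:\mb N\ra K^\times$ be completely multiplicative, let $h\geq1$, and let $C\subset(K^\times)^2$ be an irreducible curve of degree at most $D$. If $\PP((f(n),f(n+h))\in C)\geq\delta$, then $f$ is nearly monomial.
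\end{prop}

For $a,b\in K^\times$ define
$$
\Gamma(a,b):=\{(U,U'):(U,V)\in aC\text{ and }(U',V)\in bC\text{ for some }V\}.
$$
The geometric input to Proposition \ref{prop:curve} is the following.

\begin{lem}\label{lem:tri}
For each $D$ there is $M$ such that every irreducible curve $C\subset(K^\times)^2$ of degree at most $D$, over any algebraically closed field $K$, has one of the following properties.
\begin{enumerate}[(i)]
\item Some monomial $u^rv^s$, with $(r,s)\neq(0,0)$ and $|r|,|s|\leq M$, is constant on $C$.
\item There are non-zero integers $m,e$ with $|m|,|e|\leq M$, and $\lambda,c\in K$, such that each $(u,v)\in C$ satisfies $v^m=t^e$ and $u^m=(\lambda t+c)^e$ for some $t\in K$.
\item There is $Z\subset K$ with $|Z|\leq M$ such that, whenever $a/b\notin Z$, we have $|\Gamma(a,b)\cap\Gamma(a',b')|\leq M$ for all but at most $M$ pairs $(a',b')$.
\end{enumerate}
\end{lem}

\subsection{A functional equation}
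Let $X$ be a smooth irreducible projective curve over an algebraically closed field $k$. For $v\in k(X)$ we write $v$ and $v'$ for its pullbacks to $X\times X$ under the first and second projections. We call $v$ \emph{singular} at a point if it has a zero or a pole there.

\begin{lem}\label{lem:closure}
If $v\in k(X)$ is non-constant, then there are $N\geq1$ and $w\in k(X)$ with $v=w^N$, such that the algebraic closure of $k(v'/v)$ in $k(X\times X)$ is $k(w'/w)$.
\end{lem}
\begin{proof}
Write this closure as $k(Y)$ for a smooth projective curve $Y$, and put $\beta:=v'/v\in k(Y)$. If $o\in X$ and $v(o)\in k^\times$, we restrict the rational map $X\times X\dashrightarrow Y$ to $\{o\}\times X$. This gives an embedding $\iota_o:k(Y)\ra k(X)$ with $\iota_o\beta=v/v(o)$.

Since $k$ is perfect, the finite extension $k(X)/k(v)$ is simple, and so has finitely many intermediate fields. Hence infinitely many $\iota_o$ have the same image. Comparing them gives infinitely many automorphisms of $Y$ that multiply $\beta$ by constants. These preserve the set of zeros and poles of $\beta$, which has at least two points. So $Y=\mb P^1$ and the set has exactly two points. Thus $k(Y)=k(t)$ with $\beta=t^N$. Put $w:=v(o)^{1/N}\iota_ot$. Then $w^N=v$, and $t$ is a constant multiple of $w'/w$.
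\end{proof}

\begin{lem}\label{lem:FE}
Let $w,\tilde w\in k(X)$ be non-constant, let $v=w^N$ and $\tilde v=\tilde w^{\tilde N}$ with $N,\tilde N\geq1$, and suppose that $u:=v\tilde v$ is non-constant. Suppose that
\begin{equation}\label{eq:FE}
u^m=A(w'/w)\,B(\tilde w'/\tilde w)
\end{equation}
for some $m\geq1$ and rational functions $A,B$ over $k$. Then $v^m=t^e$ and $u^m=(\lambda t+c)^e$ for some $t\in k(X)$, some integer $e\neq0$ and some $\lambda,c\in k^\times$.
\end{lem}
\begin{proof}
Expand \eqref{eq:FE} in the second variable about a point $o\in X$, as a Laurent series over $k(X)$. If $w(o)=b\in k^\times$, then $A(w'/w)$ has order $0$ and leading coefficient $A(b/w)$. If $w$ is singular at $o$, it has order $i\ord_ow$ and leading coefficient a constant times $w^{-i}$, for some $i\in\mb Z$. The same holds for $B$, with an exponent $\tilde\imath$. The left-hand side has order $0$.

If $w$ and $\tilde w$ are both singular at $o$, then $u^m$ is a constant times $w^{-i}\tilde w^{-\tilde\imath}$, where $i\ord_ow+\tilde\imath\ord_o\tilde w=0$. So $\ord_ou=0$. We have shown that
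\begin{equation}\label{eq:three}
\text{$u$, $v$ and $\tilde v$ are never all singular at the same point.}
\end{equation}

Let $o$ be a zero of $u$. Exactly one of $v,\tilde v$ is singular at $o$. Suppose first that it is $\tilde v$, and put $b:=w(o)$. Then $\tilde\imath=0$, so $u^m=R(w)$, where $R(z)$ is a constant times $A(b/z)$. In particular $R(b)=0$. If $b_1\in k^\times$ is any zero or pole of $R$, the same argument at a point with $w=b_1$ shows that $R(z)$ is a constant times $A(b_1/z)$. So the divisor of $R$ on $k^\times$ is invariant under multiplication by $b_1/b$. It is therefore supported on a coset of a finite subgroup, with constant multiplicity:
$$
R(z)=c_0z^{r}(z^j-b^j)^e,\qquad j\geq1,\ e\neq0 .
$$
Applying \eqref{eq:three} at a zero and at a pole of $w$ gives $\{r,r+je\}=\{0,mN\}$. The conclusion follows with $t=w^j$ if $r=0$, and with $t=w^{-j}$ if $r=mN$.

If instead $v$ is singular at $o$, then by symmetry $\tilde v^m=t^e$ and $u^m=(\lambda t+c)^e$. Putting $t_1:=t/(\lambda t+c)$, we get $v^m=t_1^{-e}$ and $u^m=((1-\lambda t_1)/c)^{-e}$, as required.
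\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tri}]
For given $M$, each property is a first-order condition on the coefficients of $C$, and it persists when $M$ increases. Irreducibility in bounded degree is also a first-order condition. So if the lemma is false, an ultraproduct of counterexamples gives an irreducible curve $C$, over an $\aleph_1$-saturated algebraically closed field $K$, for which (i)--(iii) fail for every $M$. As (i) fails, the functions $u$, $v$ and $\tilde v:=u/v$ on $C$ are non-constant.

Let $k_0\subset K$ be a countable algebraically closed field over which $C$ is defined, and let $X$ be the smooth projective model of $C$. Using the failure of (iii) and saturation, we choose in turn:
\begin{itemize}
\item $(a,b)$ with $a/b\notin k_0$, such that for each $M$ infinitely many pairs $(a',b')$ have $|\Gamma(a,b)\cap\Gamma(a',b')|>M$;
\item $(a',b')\notin k_1^2$ with $\Gamma(a,b)\cap\Gamma(a',b')$ infinite, where $k_1:=\overline{k_0(a,b)}$;
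\item $(U,U')\notin k_2^2$ in this intersection, where $k_2:=\overline{k_1(a',b')}$.
\end{itemize}
There are then $V,V_1$ such that the pairs
$$
\mathbf x:=\big((U/a,V/a),(U'/b,V/b)\big),\qquad \mathbf x_1:=\big((U/a',V_1/a'),(U'/b',V_1/b')\big)
$$
lie in $C\times C$. Each of $U,U',V$ is algebraic over $k_1$ and any one of the others, and likewise for $U,U',V_1$ over $k_2$. So none of these four elements lies in $k_2$. At both $\mathbf x$ and $\mathbf x_1$ we have $\tilde v'/\tilde v=U'/U$.

We first show that $U'/U\notin k_1$. At $\mathbf x$ we have $v'/v=a/b\in k_1\setminus k_0$ and $v\notin k_1$, so $\mathbf x$ is a generic point of $C\times C$ over $k_0$. Suppose that $U'/U\in k_1$. Then $\tilde v'/\tilde v$ is algebraic over $k_0(v'/v)$, since otherwise $k_0(\mathbf x)\subseteq k_1$. By Lemma \ref{lem:closure}, $\tilde v'/\tilde v=A(w'/w)$ for a rational function $A$. This forces $A(z_1z_2)=A(z_1)A(z_2)$, so $A(z)=z^i$ and $\tilde v/w^i$ is constant. Then (i) holds for some $M$, a contradiction.

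Hence $U$ is algebraic over $k_1(U'/U)$. We now work at $\mathbf x_1$, and put $E:=k_1(\mathbf x_1)$ and $\beta:=v'/v=a'/b'$. Both $U$ and $a'=U/u$ are algebraic over $E$, which has transcendence degree at most $1$ over $k_1(\beta)$. Since $U$ is transcendental over $k_1(\beta,a')\subseteq k_2$, the element $a'$ must be algebraic over $k_1(\beta)$. In particular $\beta\notin k_1$, as otherwise $a',b'\in k_1$. Since also $v\notin k_2$, the point $\mathbf x_1$ is generic over $k_1$, and $E\cong k_1(X\times X)$.

Now take norms from $E(U)$ to $E$ in the identity $u=U/a'$. The norm of $U$ is algebraic over $k_1(\tilde v'/\tilde v)$, and that of $a'$ is algebraic over $k_1(v'/v)$. By Lemma \ref{lem:closure} we obtain an equation \eqref{eq:FE} over $k_1$. Lemma \ref{lem:FE} shows that (ii) holds for some $M$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:curve}}
Apply Lemma \ref{lem:tri}. In case (i), Proposition \ref{prop:hom} applied to $f^r$ and $f^{-s}$ shows that $f$ is nearly torsion.

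In case (ii), choose a completely multiplicative $F$ with $F^e=f^m$. If $(f(n),f(n+h))\in C$, then $F(n)=\zeta_1(\lambda\zeta_2F(n+h)+c)$ with $\zeta_1^e=\zeta_2^e=1$. We fix $\zeta_1,\zeta_2$ by the pigeonhole principle. By Corollary \ref{cor:line}, $F$ is nearly monomial, and hence so is $f$.

Suppose then that (iii) holds and (i) does not, and that $f$ is not nearly monomial. Let $E_p$, $H$ and $\mc P=\mc P_H$ be as in Corollary \ref{cor:dense}, and let $\alpha>0$ be small in terms of $\delta,D,h$. By Proposition \ref{prop:hom} with $g=1$, we may assume that
\begin{equation}\label{eq:atom1}
\PP(f(n)=a)\leq\alpha\quad\text{for all }a\in K .
\end{equation}
We may also assume, for all large $H$, that
\begin{equation}\label{eq:atom2}
|\{p\in\mc P:f(p)=a\}|\leq\alpha|\mc P|\quad\text{for all }a\in K .
\end{equation}
Indeed, suppose that $f$ is constant on a set $\mc P'\subseteq\mc P$ of more than $\alpha|\mc P|$ primes. For each $n$, the values $f(n-ph)$ with $p\in\mc P'$ and $n\in E_p$ then lie in a set of size at most $D$. By the Cauchy--Schwarz inequality,
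$$
\sum_{p,q\in\mc P'}\PP\big(f(n-ph)=f(n-qh)\big)\geq\frac1D\Big(\sum_{p\in\mc P'}\PP(E_p)\Big)^2\gg\alpha^2|\mc P|^2 .
$$
If this happens for arbitrarily large $H$, then $f$ is nearly monomial by Lemma \ref{lem:primes} and Proposition \ref{prop:popular}.

We now derive a contradiction, with implied constants independent of $\alpha$. Put $\kappa:=\delta^2/32$. Let $S_d$ be the set of $(p,q)\in\mc P^2$ with $p-q=d$, $\PP(E_p\cap E_q)\geq\kappa$ and $f(p)/f(q)\notin Z$. By \eqref{eq:atom2} the last condition removes at most $M\alpha|\mc P|^2$ pairs in all, so $\sum_d|S_d|\gg|\mc P|^2$. For $(p,q)\in S_d$,
\begin{equation}\label{eq:onGamma}
\PP\big((f(n),f(n+dh))\in\Gamma(f(p),f(q))\big)\geq\kappa .
\end{equation}

Let $k:=\lceil2/\kappa\rceil$. If $(f(p),f(q))$ took more than $k(M+1)$ values on $S_d$, then by (iii) we could select $k$ of them whose sets $\Gamma$ meet pairwise in at most $M$ points. By \eqref{eq:atom1}, \eqref{eq:onGamma} and inclusion--exclusion we would get $1\geq k\kappa-k^2M\alpha$, which is false for small $\alpha$. So $f(p)$ takes $O(1)$ values on each $S_d$.

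Let $\mc N$ count the quadruples in $\mc P^4$ with $p-q=p'-q'$ and $f(p)=f(p')$. By the Cauchy--Schwarz inequality,
$$
\mc N\gg\sum_d|S_d|^2\gg|\mc P|^4/H .
$$
On the other hand, \eqref{eq:atom2} and Lemma \ref{lem:primes} give
$$
\mc N=\sum_{\substack{p,p'\in\mc P\\ f(p)=f(p')}}r(p-p')\leq(\alpha|\mc P|^2)^{1/2}\Big(\sum_dr(d)^3\Big)^{1/2}\ll\alpha^{1/2}|\mc P|^4/H .
$$
For small $\alpha$ these bounds are incompatible. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:linear}}\label{sec:proofs}
\begin{proof}[Proof of Theorem \ref{thm:main}]
As explained in Section \ref{subsec:limit}, we assume \eqref{eq:hyp} for $\PP$ and show that $f$ is nearly monomial. The hypothesis on $P$ says that $P(U,v)$ is a non-zero polynomial for each $v\in K$. This is unaffected by rescaling the variables.

We first reduce to completely multiplicative functions. We have $\PP(f(n)\neq0)\gg1$, and the events $p\,\|\,n$ are independent with probabilities $(p-1)/p^2$. So $\{p:f(p)=0\}$ has mass $O(1)$. Let $f^*$ be completely multiplicative, with $f^*(p)=f(p)$ if $f(p)\neq0$ and $f^*(p)=1$ otherwise, and define $g^*$ in the same way. It suffices to show that $f^*$ is nearly monomial.

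Uniformly in $x$ and $k$ we have $\PP_x(k\mid L_i(n))\ll1/k$. Hence the squarefull part of $L_i(n)$ exceeds $R$ with probability $O(R^{-1/2})$. We may thus fix both squarefull parts while keeping probability $\gg1$ in \eqref{eq:hyp}. On the resulting set, $f(L_1(n))/f^*(L_1(n))$ and $g(L_2(n))/g^*(L_2(n))$ are non-zero constants. After rescaling the variables of $P$, we may therefore assume that $f=f^*$ and $g=g^*$.

Next we eliminate $g$. Put $b:=a_2b_1-a_1b_2\neq0$, so that $a_2L_1(n)=a_1L_2(n)+b$. After another rescaling,
$$
\mc A:=\{n:P(f(n+b),g(n))=0\}
$$
has probability $\gg1$. Since $\PP(p\mc A)=\PP(\mc A)/p$, we have $\sum_{p\leq z}\PP(p\mc A)\geq2$ for some $z\ll1$. So $\PP(p\mc A\cap q\mc A)\gg1$ for two distinct primes $p,q\leq z$. For $n$ in this intersection, $(U,U',V)=(f(n+pb),f(n+qb),g(n))$ satisfies
$$
P\big(U/f(p),V/g(p)\big)=P\big(U'/f(q),V/g(q)\big)=0 .
$$
These equations have finitely many solutions for each $V$, so they define a set of dimension at most $1$. By B\'ezout's theorem, its projection to the $(U,U')$-plane lies in a union of $O(1)$ irreducible curves of degree $O(1)$. One of these curves contains $(f(n+pb),f(n+qb))$ with probability $\gg1$. Proposition \ref{prop:curve}, with $h=|(p-q)b|$, completes the proof.
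\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
We again pass to the limit, and by symmetry we take $a>0$. If $b\neq0$ and the solutions with $f(n)f(n+a)=0$ have probability at least $\delta/2$, then $f$ takes one of the non-zero values $b/A$ and $-b/B$ with probability $\gg1$. Passing to $f^*$ as above and using Proposition \ref{prop:hom} with $g=1$, we see that $f$ is nearly torsion. Otherwise, passing to $f^*$ gives $\PP(f^*(n)=\lambda f^*(n+a)+c)\gg1$ for some $\lambda,c\in K$, and Corollary \ref{cor:line} applies.
\end{proof}

\section{Gaps and the proofs of the corollaries}
Given a sparse set $\mc E$, let $n_{\mc E}$ be the product of the prime powers $p^k\,\|\,n$ with $p\in\mc E$ or $k\geq2$. The possible values of $n_{\mc E}$ have a convergent sum of reciprocals. Hence any set of positive upper logarithmic density has a subset of positive upper logarithmic density on which $n_{\mc E}$ and $(n+h)_{\mc E}$ are constant.

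When $f=g$, Theorem \ref{thm:main} applies to every non-zero $P$. Indeed, we may pass to an irreducible factor, losing a factor $D$ in the density, and exchange the two forms if this factor lies in $K[V]$.

\begin{proof}[Proof of Corollary \ref{cor:iff}]
If (i) holds, apply Theorem \ref{thm:main} for each $y$. One pair $(m,r)$ serves for arbitrarily large $y$, and this gives (ii). In characteristic $\ell$ we have $p^{\ell-1}=1$ for $p\neq\ell$, so we may replace $(m,r)$ by $(m(\ell-1),0)$.

Conversely, assume (ii) with exceptional set $\mc E$, taking $r=0$ in positive characteristic. Fixing $n_{\mc E}$ and $(n+h)_{\mc E}$, we get $f(n)^m=cn^r$ and $f(n+h)^m=c'(n+h)^r$ on a set of positive upper logarithmic density, with $c,c'\in K^\times$. If $r=0$, take $P=U^m-c$. Otherwise eliminate $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mod}]
Fix $\delta>0$, and let $M$ be the resulting constant from Theorem \ref{thm:main}. If $f(p)^m=p^r$ in $\mb Q$, then $r/m$ is a non-negative integer and $|f(p)|=p^{r/m}$. So we can choose $y$ such that $\Delta(f;m,r;y)>M$ over $\mb Q$ for all $1\leq m\leq M$ and $|r|\leq M$. For large $\ell$ these inequalities persist over $\mb F_\ell$. Thus the first maximum is less than $\delta$ once $x\geq x_0$, and $x_0$ does not depend on $\ell$. The second assertion follows in the same way from Theorem \ref{thm:linear}.
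\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
The first claim is Theorem \ref{thm:linear} with $K=\mb Q$ and $y\ra\infty$. For the second we follow the last step of \cite[Sec.~6]{ManGap}. Restrict to solutions with a fixed value of $d=(n,a)$, and write $n=dn'$ and $a=da'$. Then $f(d)\mid b$, and $f(n'+a')-f(n')=b':=b/f(d)$. Let $\mc E:=\{p:|f(p)|\neq p\}$. Fixing $n'_{\mc E}$, $(n'+a')_{\mc E}$ and two signs, we find rationals $c,c'$ with $f(n')=cn'$ and $f(n'+a')=c'(n'+a')$ for infinitely many of these $n'$. Therefore $c=c'=b'/a'$. Since $cn'$ is an integer and $(n',a')=1$, we conclude that $a'\mid b'$.
\end{proof}

\end{document}
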